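\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{How many linear measurements does\\ a low-rank approximation need?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Block Krylov iteration finds a rank-$r$ approximation of an $n\times n$ matrix, within a factor $1+\eps$ of the best in the operator norm, from $O(nr\log n/\sqrt\eps)$ linear measurements. This paper proves that every algorithm needs $\Omega(nr\log(n/r)/\sqrt\eps)$ measurements, even if it may choose arbitrary linear functionals one at a time, provided that $n/r$ exceeds a fixed power of $2/\eps$. We also prove matching lower bounds on the number of rounds of adaptivity and on the cost of estimating the operator norm. Thus the optimality of Krylov methods, known for matrix-vector products, extends to all linear measurements.
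\end{abstract}

\begin{center}
adaptive sensing, low-rank approximation, Krylov methods, lower bounds
\end{center}

\section{Introduction}

Many algorithms for large matrices never read their input entry by entry. They see a matrix $M\in\R^{n\times n}$ only through linear measurements
\begin{equation}\label{eq:model}
y_t=\ip{A_t}{M}=\Tr(A_t^*M),\qquad t=1,\dots,m,
\end{equation}
where $A_t$ may depend on $y_1,\dots,y_{t-1}$ and on a random seed. We say that an algorithm uses $k$ \emph{rounds} if its measurements come in $k$ batches, each determined by the seed and the outcomes of the earlier batches. A basic task is to find a matrix $\widehat M$ of rank at most $r$ such that
\begin{equation}\label{eq:goal}
\|M-\widehat M\|\le(1+\eps)\,\sigma_{r+1}(M).
\end{equation}
Here the singular value $\sigma_{r+1}(M)$ is the smallest error that any such matrix can have.

The standard solution is block Krylov iteration. Musco and Musco~\cite{MM} showed that it achieves (\ref{eq:goal}) with probability $0.99$ using $O(r\log n/\sqrt\eps)$ products of $M$ or $M^*$ with a vector, arranged in $O(\log n/\sqrt\eps)$ rounds. One product consists of $n$ linear measurements, so the costs are
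\begin{equation}\label{eq:krylov}
m=O\left(\frac{nr\log n}{\sqrt\eps}\right),\qquad k=O\left(\frac{\log n}{\sqrt\eps}\right).
\end{equation}

\subsection{An objection}

The first count in (\ref{eq:krylov}) is much larger than the size of the answer. A matrix of rank $r$ has fewer than $2nr$ degrees of freedom, and if the top right singular vectors were known, $nr$ measurements would give the best approximation exactly. The extra factor $\log n/\sqrt\eps$ is spent on looking for those vectors.

One may suspect that matrix-vector products are to blame. A product commits $n$ measurements to one direction before any of their outcomes is seen, and all of its sensing matrices have rank one. The model (\ref{eq:model}) allows an algorithm to change course after every number it receives, and to use sensing matrices of any rank. This kind of freedom can matter: in sparse recovery, adaptivity reduces a logarithmic overhead to a doubly logarithmic one~\cite{IPW}.

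\subsection{Do general measurements help?}

We therefore place no restriction on the sensing matrices or on computation, and ask:
\begin{quote}
\emph{Can some other sequence of linear measurements achieve (\ref{eq:goal}) with fewer measurements, or in fewer rounds, than (\ref{eq:krylov})?}
\end{quote}
Our main result rules out both possibilities.

\begin{thm}\label{thm:main}
There are absolute constants $c_0,C_0>0$ with the following property. Let $0<\eps\le1$ and
\begin{equation}\label{eq:range}
n/r\ge(2/\eps)^{C_0}.
\end{equation}
Suppose that an algorithm takes at most $m$ adaptive linear measurements and, for every $M\in\R^{n\times n}$, achieves (\ref{eq:goal}) with probability at least $2/3$. Then
\begin{equation}\label{eq:main-a}
m\ge c_0\,\frac{nr\log(n/r)}{\sqrt\eps}.
\end{equation}
If the algorithm uses at most $k$ rounds and $n^2/m\ge(2/\eps)^{C_0}$, then also
\begin{equation}\label{eq:main-b}
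k\ge c_0\,\frac{\log(n^2/m)}{\sqrt\eps}.
\end{equation}
\end{thm}

Some condition like (\ref{eq:range}) is needed, since $n^2$ measurements in one round reveal $M$.\footnote{We have not optimized $C_0$, and we do not determine the complexity outside the range (\ref{eq:range}). When $r=n^{1-o(1)}$, a gap between $\log(n/r)$ and $\log n$ also remains. The proof uses only the row space of $\widehat M$, so the bounds apply equally to algorithms that output just this subspace.} When $r$ is polynomially smaller than $n$, the theorem determines both costs up to constants.

\begin{cor}
Fix $\beta\in(0,1)$, and let $r\le n^{1-\beta}$ and $2n^{-\beta/C_0}\le\eps\le1$. The least number of adaptive linear measurements that achieves (\ref{eq:goal}) is $\Theta(nr\log n/\sqrt\eps)$. Even with $n^{2-\beta}$ measurements, $\Omega(\log n/\sqrt\eps)$ rounds are needed. The implied constants depend only on $\beta$.
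\end{cor}
\begin{proof}
We have $(2/\eps)^{C_0}\le n^\beta\le n/r$, so (\ref{eq:main-a}) applies with $\log(n/r)\ge\beta\log n$. In the same way (\ref{eq:main-b}) applies when $m\le n^{2-\beta}$. The upper bound is (\ref{eq:krylov}).
\end{proof}

The cost does not come from having to output vectors. The top singular value alone is as expensive as a rank-one approximation.

\begin{thm}\label{thm:norm}
Let $0<\eps\le1$ and $n\ge(2/\eps)^{C_0}$. Suppose that an algorithm takes at most $m$ adaptive linear measurements and, for every $M\in\R^{n\times n}$, outputs a number in $[\|M\|,(1+\eps)\|M\|]$ with probability at least $2/3$. Then $m\ge c_0\,n\log n/\sqrt\eps$.
\end{thm}

The Lanczos method with a random start attains this bound up to a constant~\cite{KuW}. Without adaptivity, order $n^2$ measurements are needed~\cite{LW}.

\subsection{Related work}

Sharp lower bounds are known when the algorithm is restricted to matrix-vector products. Simchowitz, El Alaoui, and Recht~\cite{SER} proved that finding a top $r$-dimensional eigenspace takes $\Omega(r\log n/\sqrt{\mathrm{gap}})$ products. Bakshi and Narayanan~\cite{BN} proved that (\ref{eq:goal}) with $r=1$ takes $\Omega(\log n/\sqrt\eps)$ products. From~\cite{SER} we take the plan of planting a spike just above the spectral threshold, bounding recursively its overlap with the queries, and handling rank $r$ through a net and the growth of a determinant.

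The closest work in the model (\ref{eq:model}) is by Kacham and Woodruff~\cite{KW}. They showed that recovering a planted low-rank matrix with $s$ measurements per round takes
$$
\Omega\left(\frac{\log(n^2/s)}{\log\log n}\right)
$$
rounds, and deduced round lower bounds for low-rank approximation. The bound (\ref{eq:main-b}) removes the factor $\log\log n$ and supplies the dependence on $\eps$. A bound on rounds does not constrain algorithms that use many small rounds, and for the total number of general adaptive measurements we know of no earlier bound beyond the order $nr$ given by counting parameters.

Our starting point is the lower bound of Cand\`es and Davenport~\cite{CD} for estimating a sparse vector. They avoid all assumptions on the sensing matrix $A$ by drawing the signal $x$ from a nearly isotropic distribution. The energy that $A$ collects is then controlled by its Frobenius norm:
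\begin{equation}\label{eq:CD}
\E\|Ax\|^2=\Tr(A^*A\,\E xx^*)\le\|A\|_F^2\,\|\E xx^*\|.
\end{equation}
An adaptive design depends on the signal, so (\ref{eq:CD}) has to be applied to the posterior distribution; see~\cite{ACD,PW} for adaptive lower bounds in the sparse setting. The posterior of a product $UV^*$ is complicated. However, once $U$ is revealed, the posterior of $V$ is Gaussian with covariance at most the identity, whatever the algorithm has done. Thus (\ref{eq:CD}) controls everything but the posterior mean, and that mean is bounded by the energy collected from $U$. Exchanging the two factors closes the recursion.

A second difficulty is that general measurements can explore many directions partially, so there is no sequence of query vectors to count. We handle this with a deterministic inequality for determinants. Section~\ref{sec:proof} proves (\ref{eq:main-a}), and Section~\ref{sec:det} proves that inequality.

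\subsection{Notation}

All matrices are real and $A^*$ is the transpose. We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $A\preceq B$ when $B-A$ is positive semidefinite. We set
$$
\delta=\sqrt\eps,\qquad \ell=\log(n/r).
$$
The letters $c,C$ denote positive absolute constants that may change from line to line. They do not depend on $C_0$, which is chosen last and large, and (\ref{eq:range}) is assumed throughout. We use standard facts on nets, Gaussian concentration, and Gaussian quadratic forms from~\cite{V}. One of them is that an $n\times r$ standard Gaussian matrix has norm at most $\sqrt n+\sqrt r+s$ with probability at least $1-2e^{-cs^2}$.

\section{Proof of Main Result}\label{sec:proof}

This section proves (\ref{eq:main-a}). The proofs of (\ref{eq:main-b}) and Theorem~\ref{thm:norm} use the same tools and appear in the Appendix. We run the algorithm on
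\begin{equation}\label{eq:spike}
M=\frac{G}{\sqrt n}+\frac{\lambda}{n}UV^*,\qquad\lambda=1+6\delta,
\end{equation}
where $G\in\R^{n\times n}$ and $U,V\in\R^{n\times r}$ have independent $\cN(0,1)$ entries. By averaging, we may fix the seed so that the algorithm is deterministic and succeeds with probability at least $2/3$ over $M$. The first lemma, proved in the Appendix, says that success nearly amounts to locating every direction of $V$.

\begin{lemma}\label{lem:reduce}
With probability at least $0.99$,
\begin{equation}\label{eq:good}
\|U\|,\|V\|\le2\sqrt n,\qquad\|G\|\le(2+\eps/2)\sqrt n,\qquad\sigma_r(M)\ge2+4\eps.
\end{equation}
There is a procedure that, given $\widehat M$, takes $q\le C\delta^{-1}\log(2/\delta)$ further rounds of $nr$ measurements and returns an orthogonal projection $P$ of rank at most $r$. Whenever (\ref{eq:goal}) and (\ref{eq:good}) hold,
\begin{equation}\label{eq:overlap}
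V^*PV\succeq\frac{\eps^2n}{36}\,I.
\end{equation}
\end{lemma}

Now consider any deterministic algorithm with $m\le n^2$ measurements. As in~\cite{PW,KW}, we may assume that $A_1,\dots,A_m$ are orthonormal: apply Gram--Schmidt, and replace redundant or unused measurements by new directions. This loses no information and does not add rounds. Given $U$ and $V$, the variables $g_t=\ip{A_t}{G}$ are then independent $\cN(0,1)$, because $A_t$ is determined by $g_1,\dots,g_{t-1}$ and is orthogonal to $A_1,\dots,A_{t-1}$. Define
$$
Q_t=\frac1n\sum_{s\le t}A_s^*A_s\qquad\text{and}\qquad Q_t'=\frac1n\sum_{s\le t}A_sA_s^*.
$$
For a unit vector $w$, Bessel's inequality gives $\sum_s\|A_sw\|^2=\sum_{i=1}^n\sum_s\ip{A_s}{e_iw^*}^2\le n$. Hence
$$
0\preceq Q_t,Q_t'\preceq I,\qquad\Tr Q_t=\Tr Q_t'=t/n.
$$

The next lemma is our adaptive form of (\ref{eq:CD}). Put $\alpha=\delta/2$ and $\rho=\lambda^2(1+\alpha)/(1-\alpha)$, so that $1+\delta\le\rho\le1+C\delta$.

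\begin{lemma}\label{lem:iso}
Fix a unit vector $\theta\in\R^r$ and let $u=U\theta$, $v=V\theta$. Let $t\le m$ be a fixed time or a stopping time of the outcomes, and let $P$ be a function of $y_1,\dots,y_t$ with $0\preceq P\preceq I$. For every $\omega>0$, with probability at least $1-2e^{-\omega}$,
\begin{equation}\label{eq:iso}
v^*Pv\le\rho\,u^*Q_t'u+\frac{18(\Tr P+\omega)}{\delta}.
\end{equation}
The same holds with $u$ and $v$ exchanged and $Q_t$ in place of $Q_t'$.
\end{lemma}
\begin{proof}
Condition on $U$ and $V(I-\theta\theta^*)$, which are independent of $v\sim\cN(0,I)$. After a known term is subtracted, $\sqrt n\,y_s$ equals $\ip{h_s}{v}+g_s$, where $h_s=\lambda A_s^*u/\sqrt n$ is known before $y_s$ is seen. By Bayes' rule, the posterior of $v$ at time $t$ is $\cN(\widehat v_t,\Sigma)$ for some $\widehat v_t$, with $\Sigma=(I+\sum_{s\le t}h_sh_s^*)^{-1}$. In particular,
$$
\Sigma\preceq I,\qquad\Tr(I-\Sigma)\le\sum_{s\le t}\|h_s\|^2=\lambda^2u^*Q_t'u.
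$$

The prior expectation of $e^{\alpha\|v\|^2/2}$ is $(1-\alpha)^{-n/2}$. Its posterior expectation is
$$
\det(I-\alpha\Sigma)^{-1/2}\exp\left(\frac\alpha2\,\widehat v_t^*(I-\alpha\Sigma)^{-1}\widehat v_t\right)\ge\det(I-\alpha\Sigma)^{-1/2}e^{\alpha\|\widehat v_t\|^2/2}.
$$
By Markov's inequality, with probability at least $1-e^{-\omega}$ the posterior expectation is at most $e^\omega$ times the prior one. In that case
$$
\alpha\|\widehat v_t\|^2\le2\omega+\log\det\left(I+\frac{\alpha}{1-\alpha}(I-\Sigma)\right)\le2\omega+\frac{\alpha}{1-\alpha}\Tr(I-\Sigma),
$$
and so
\begin{equation}\label{eq:mean}
\|\widehat v_t\|^2\le\frac{\lambda^2}{1-\alpha}\,u^*Q_t'u+\frac{2\omega}{\alpha}.
\end{equation}

Under the posterior $P$ is fixed, and (\ref{eq:CD}) bounds the mean of $\|P^{1/2}(v-\widehat v_t)\|^2$ by $\Tr P$. Since $\|P^{1/2}\Sigma^{1/2}\|\le1$, Gaussian concentration gives $\|P^{1/2}(v-\widehat v_t)\|\le\sqrt{\Tr P}+\sqrt{2\omega}$ with probability at least $1-e^{-\omega}$. Then
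$$
v^*Pv\le(1+\alpha)\|\widehat v_t\|^2+(1+1/\alpha)(2\Tr P+4\omega),
$$
and (\ref{eq:iso}) follows from (\ref{eq:mean}) and $\alpha\le1/2$. For the last claim, transpose $M$.
\end{proof}

Combining Lemma~\ref{lem:iso} with Lemma~\ref{lem:det} below, we obtain a limit on what $m$ measurements can reveal about $V$.

\begin{prop}\label{prop}
Let $P$ be a function of $y_1,\dots,y_m$ with $0\preceq P\preceq I$ and $\Tr P\le m/n+r$. With probability at least $1-n^{-20}$,
\begin{equation}\label{eq:prop}
\log\det\left(I+\frac{V^*PV}{F}\right)\le C\delta\left(\frac mn+r\right),\qquad\text{where}\quad F=\frac{C(m/n+r\ell)}{\eps}.
\end{equation}
The same holds with $U$ in place of $V$.
\end{prop}
\begin{proof}
List the rows of $A_1/\sqrt n,\dots,A_m/\sqrt n$ in order as $a_1^*,\dots,a_N^*$, where $N=nm\le n^3$. Let $S_j=\sum_{i\le j}a_ia_i^*$, so that $S_{nt}=Q_t$ and $\|a_j\|^2\le1/n$. If $nt<j\le n(t+1)$, then $a_j$ and $S_j$ are functions of $y_1,\dots,y_t$. For every such $t$ and $j$ we use the two test matrices
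$$
2S_j-S_j^2\qquad\text{and}\qquad a_ja_j^*/\|a_j\|^2
$$
at time $t$, taking the second to be zero if $a_j=0$. We also use $P$ at time $m$. Each test matrix $P'$ lies between $0$ and $I$ and has trace at most $2m/n+r$.

Apply Lemma~\ref{lem:iso} to every test matrix, and its exchanged version to every $Q_t'$. Do so for all $\theta$ in an $(r/n)$-net of the unit sphere, of size at most $(3n/r)^r$. Since $\log n\le2r\ell$, we can choose $\omega=Cr\ell$ so that, with probability at least $1-n^{-20}$, all these inequalities hold and $\|U\|,\|V\|\le2\sqrt n$. The quadratic forms in $\theta$ then have norm at most $Cn$, so passing from the net to the sphere costs an additive $Cr$. Therefore
$$
V^*P'V\preceq\rho\,U^*Q_t'U+F_0I,\qquad U^*Q_t'U\preceq\rho\,V^*Q_tV+F_0I,
$$
with $F_0=C(m/n+r\ell)/\delta$. Let $\gamma=\rho^2-1\le C\delta$, and choose the constant in $F$ so that $F\ge F_0/(\rho-1)$. The two inequalities combine to give
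\begin{equation}\label{eq:closed}
V^*P'V\preceq(1+\gamma)V^*Q_tV+\gamma FI.
\end{equation}

Set $B_j=FI+V^*S_jV$, and note that $Q_t\preceq S_{j-1}\preceq S_j$ for $j>nt$. We claim that
\begin{equation}\label{eq:growth}
\log\det(B_N/F)\le C\gamma(m/n+r).
\end{equation}
Taking $P'=2S_j-S_j^2$ in (\ref{eq:closed}) yields $V^*(S_j-S_j^2)V\preceq\gamma B_j$. If $\gamma\le1/100$, the claim is then Lemma~\ref{lem:det}. If $\gamma>1/100$, we use the second test matrix, which yields $V^*a_ja_j^*V\preceq(1+\gamma)\|a_j\|^2B_{j-1}$. Hence $\det B_j/\det B_{j-1}\le1+101\gamma\|a_j\|^2$, and the claim follows from $\sum_j\|a_j\|^2=m/n$.

Finally, $P'=P$ gives $FI+V^*PV\preceq(1+\gamma)B_N$. With (\ref{eq:growth}), this proves (\ref{eq:prop}).
\end{proof}

We can now prove (\ref{eq:main-a}). Assume that $m\le nr\ell/\delta$, since otherwise we are done. Append the procedure of Lemma~\ref{lem:reduce} to the algorithm. By (\ref{eq:range}), the total number of measurements is $m+qnr\le2nr\ell/\delta\le n^2$, so Proposition~\ref{prop} applies to the extended algorithm with $F\le Cr\ell/\delta^3$. With positive probability both (\ref{eq:overlap}) and (\ref{eq:prop}) hold, and thus
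$$
r\log\frac{c\,\delta^7n}{r\ell}\le C\delta\left(\frac mn+qr+r\right).
$$
Since $\delta(q+1)\le C\log(2/\delta)$, this gives
$$
C\delta\,\frac mn\ge r\bigl(\ell-\log\ell-C\log(2/\delta)\bigr).
$$
By (\ref{eq:range}) we have $\ell\ge C_0\log(2/\eps)$, so the right side is at least $r\ell/2$ when $C_0$ is large. This is (\ref{eq:main-a}).

\section{Growth of the Determinant}\label{sec:det}

It remains to prove the inequality behind (\ref{eq:growth}). An eigenvalue of $S_j$ near $0$ marks a direction that has hardly been measured, and an eigenvalue near $1$ marks a direction that has been measured almost completely. The hypothesis (\ref{eq:hyp}) below says that the directions in between hold only a fraction $\gamma$ of the energy collected so far. The lemma concludes that the log-determinant grows by $O(\gamma)$ per unit of trace, at a rate that does not depend on $r$.

The triangular matrix in the proof comes from the online regression method of Vovk~\cite{Vovk} and Azoury and Warmuth~\cite{AW}, and (\ref{eq:identity}) is a matrix form of the telescoping sum used to analyze that method.

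\begin{lemma}\label{lem:det}
Let $a_1,\dots,a_N\in\R^n$ satisfy $\|a_j\|^2\le1/2$, and suppose that $S_j=\sum_{i\le j}a_ia_i^*\preceq I$ for all $j$. Let $V\in\R^{n\times r}$, $F>0$, and $B_j=FI+V^*S_jV$. If $0<\gamma\le1/100$ and
\begin{equation}\label{eq:hyp}
V^*(S_j-S_j^2)V\preceq\gamma B_j\qquad\text{for all }j,
\end{equation}
then $\log\det(B_N/F)\le256\gamma\,(12\Tr S_N+r)$.
\end{lemma}
\begin{proof}
Let $x_j=V^*a_j$, $d_j=x_j^*B_j^{-1}x_j$, and $D=\operatorname{diag}(d_1,\dots,d_N)$. Since $B_{j-1}=B_j-x_jx_j^*$,
\begin{equation}\label{eq:logdet}
\log\det(B_N/F)=-\sum_j\log(1-d_j).
\end{equation}
We will show that each $d_j$ is small and then bound $\Tr D$.

Let $\Gamma$ be the $N\times N$ Gram matrix with entries $\ip{a_i}{a_j}$. It has the same nonzero eigenvalues as $S_N$, so $|p|_\Gamma=(p^*(I-\Gamma)p)^{1/2}$ is a seminorm on $\R^N$. For $\theta\in\R^r$ put
$$
p_j(\theta)=(x_1^*\theta,\dots,x_j^*\theta,0,\dots,0)\in\R^N.
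$$
Then $\|p_j(\theta)\|^2=\theta^*V^*S_jV\theta$ and $p_j(\theta)^*\Gamma p_j(\theta)=\|S_jV\theta\|^2$. Thus (\ref{eq:hyp}) reads
\begin{equation}\label{eq:semi}
|p_j(\theta)|_\Gamma^2\le\gamma\,\theta^*B_j\theta.
\end{equation}
We have $p_j(\theta)-p_{j-1}(\theta)=(x_j^*\theta)e_j$ and $|e_j|_\Gamma^2=1-\|a_j\|^2\ge1/2$. The triangle inequality gives $(x_j^*\theta)^2\le8\gamma\,\theta^*B_j\theta$ for every $\theta$, that is,
\begin{equation}\label{eq:step}
d_j\le8\gamma.
\end{equation}

Next, let $L$ be the strictly lower triangular matrix with $L_{ji}=x_j^*B_j^{-1}x_i$ for $i<j$. Its $j$th row is $p_{j-1}(B_j^{-1}x_j)$. By (\ref{eq:semi}) and $B_{j-1}\preceq B_j$, this row has squared seminorm at most $\gamma d_j$. Therefore
\begin{equation}\label{eq:Lsmall}
\Tr\bigl(L(I-\Gamma)L^*\bigr)\le\gamma\Tr D.
\end{equation}
For $\xi\in\R^N$ let $w_j=\sum_{i\le j}\xi_ix_i$, so that $(L\xi)_j=x_j^*B_j^{-1}w_{j-1}$. The Sherman--Morrison formula $B_{j-1}^{-1}=B_j^{-1}+B_j^{-1}x_jx_j^*B_j^{-1}/(1-d_j)$ yields
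$$
w_j^*B_j^{-1}w_j-w_{j-1}^*B_{j-1}^{-1}w_{j-1}=2\xi_j(L\xi)_j+d_j\xi_j^2-\frac{(L\xi)_j^2}{1-d_j}.
$$
Write $w_N^*B_N^{-1}w_N=\xi^*H\xi$, where $H\succeq0$ has rank at most $r$. Summing over $j$, we get
\begin{equation}\label{eq:identity}
L+L^*+D=L^*(I-D)^{-1}L+H.
\end{equation}

Now put $\kappa=64\gamma$ and
$$
W=(I+L/\kappa)^{-1},\qquad X=I-W=LW/\kappa=WL/\kappa.
$$
The matrix $X$ is strictly lower triangular, and $W$ has unit diagonal. Multiply (\ref{eq:identity}) by $W^*$ on the left and by $W/\kappa$ on the right. Since $W^*LW/\kappa=X-X^*X$, the result is
\begin{equation}\label{eq:resolvent}
X+X^*+\frac1\kappa W^*DW=2X^*X+\kappa X^*(I-D)^{-1}X+H',
\end{equation}
where $H'=W^*HW/\kappa\succeq0$ has rank at most $r$.

We use (\ref{eq:resolvent}) twice. First evaluate it at a unit vector $\xi$, and let $s=\|X\xi\|$. As $D\preceq(\kappa/8)I$ by (\ref{eq:step}),
$$
0\le\xi^*H'\xi\le2s-2s^2+(1+s)^2/8.
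$$
The right side is always at most $1$, and it is negative for $s\ge2$. Hence
$$
\|X\|\le2,\qquad\|W\|\le3,\qquad\Tr H'\le r.
$$
Second, take the trace of (\ref{eq:resolvent}). We have $\Tr X=0$, and $\Tr(W^*DW)\ge\Tr D$ because each row of $W$ has norm at least $1$. Also $\kappa/(1-8\gamma)\le1$. It follows that
$$
\frac{\Tr D}{\kappa}\le3\|X\|_F^2+r.
$$
On the other hand, (\ref{eq:Lsmall}) and $X=WL/\kappa$ give
$$
\|X\|_F^2=\Tr(X\Gamma X^*)+\Tr\bigl(X(I-\Gamma)X^*\bigr)\le4\Tr S_N+\frac{9\gamma}{\kappa^2}\Tr D.
$$
Since $27\gamma/\kappa<1/2$, the last two displays imply $\Tr D\le2\kappa(12\Tr S_N+r)$. By (\ref{eq:step}), the right side of (\ref{eq:logdet}) is at most $2\Tr D$, which completes the proof.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of (\ref{eq:main-b}) in Theorem~\ref{thm:main}]
Let $\ell'=\log(n^2/m)$. We may assume that $k\le\ell'/\delta$. For large $C_0$, (\ref{eq:main-a}) gives $m\ge nr$. Appending the procedure of Lemma~\ref{lem:reduce} produces an algorithm with $k'=k+q$ rounds and $m'\le(1+q)m\le n^2$ measurements.

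Let $u,v$ be the first columns of $U,V$. Let $t_j$ be the time at which round $j$ ends, with $t_0=0$, and put
$$
E_j=\max\{v^*Q_{t_j}v,\ u^*Q'_{t_j}u\}.
$$
The matrices $Q_{t_j}$ and $Q'_{t_j}$ are already determined at time $t_{j-1}$. Apply Lemma~\ref{lem:iso} to them at that time, and to the output $P$ at time $t_{k'}$, with $\omega=\log(400(k'+1))$. With probability at least $0.99$,
$$
E_j\le\rho E_{j-1}+F_1\quad(1\le j\le k'),\qquad v^*Pv\le\rho E_{k'}+F_1,
$$
where $F_1=18(m'/n+\omega)/\delta\le(2/\delta)^C\ell'm/n$. As $E_0=0$, comparison with (\ref{eq:overlap}) shows that
$$
\frac{\eps^2n}{36}\le\frac{F_1\rho^{k'+1}}{\rho-1}.
$$
Take logarithms and use $\delta\le\rho-1\le C\delta$ together with the bound on $q$. This gives
$$
C\delta k\ge\ell'-\log\ell'-C\log(2/\delta)\ge\ell'/2,
$$
where the last step uses $\ell'\ge C_0\log(2/\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
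Take $r=1$ in (\ref{eq:spike}) and write $u,v$ for $U,V$. By (\ref{eq:good}), the output is at least $2+4\eps$ with probability at least $0.65$. On the input $G/\sqrt n$, it is at most $(1+\eps)(2+\eps/2)\le2+3\eps$ with probability at least $0.65$. So for some seed, the two laws of $y=(y_1,\dots,y_m)$ are at total variation distance at least $0.3$. We fix this seed, suppose that $m<c_0n\log n/\delta$, and show that the Kullback--Leibler (KL) divergence between these laws is small.

We first record a scalar bound. If $g\sim\cN(0,1)$ is independent of $\zeta$, then
\begin{equation}\label{eq:scalar}
\mathrm{KL}(\zeta+g\,\|\,g)\le C\bigl((\E\zeta)^2+\E\zeta^4\bigr).
\end{equation}
To see this, let $\Omega=\{|\zeta|\le1\}$. If $\Omega$ has probability below $1/2$, then $\E\zeta^4\ge1/2$, and convexity bounds the divergence by $\E\zeta^2/2\le\E\zeta^4$. Otherwise, convexity bounds it by $\E\zeta^4/2$ plus the divergence for $\zeta$ conditioned on $\Omega$. Let $\zeta',\zeta''$ be independent draws from this conditional law. The latter divergence is at most the $\chi^2$ divergence
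$$
\E e^{\zeta'\zeta''}-1\le(\E\zeta')^2+(\E\zeta'^2)^2\le8\bigl((\E\zeta)^2+\E\zeta^4\bigr)+2\E\zeta^4.
$$
This proves (\ref{eq:scalar}).

Under (\ref{eq:spike}) we have $\sqrt n\,y_t=\zeta_t+g_t$ with $\zeta_t=\lambda u^*A_tv/\sqrt n$. By the chain rule and (\ref{eq:scalar}), the divergence between the two laws of $y$ is at most
\begin{equation}\label{eq:chain}
C\sum_{t\le m}\Bigl(\E\bigl(\E[\zeta_t\mid y_1,\dots,y_{t-1}]\bigr)^2+\E\zeta_t^4\Bigr).
\end{equation}

Let $\widehat u_t=\E[u\mid v,y_1,\dots,y_t]$ and $\widehat v_t=\E[v\mid u,y_1,\dots,y_t]$, and put $b=n^{0.1}$. If $c_0$ is small and $C_0$ is large, Proposition~\ref{prop} shows that each of $v^*Q_tv$, $u^*Q_t'u$, and $\|A_tv\|^2$ is at most $n^{0.05}$ with probability at least $1-n^{-20}$. Using (\ref{eq:mean}) with $\omega=20\log n$, we see that each of
$$
\|\widehat u_t\|^2,\qquad\|\widehat v_t\|^2,\qquad\|A_tv\|^2
$$
is at most $b$ with probability at least $1-2n^{-20}$. Each also has eighth moment at most $Cn^8$, by Jensen's inequality and $\|A_t\|\le1$. By Cauchy--Schwarz, each therefore has fourth moment at most $Cb^4$.

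Given $v$ and $y_1,\dots,y_{t-1}$, the vector $u$ is Gaussian with mean $\widehat u_{t-1}$ and covariance at most $I$. Hence
$$
\E\zeta_t^4\le\frac{C}{n^2}\,\E\bigl[(1+\|\widehat u_{t-1}\|^4)\|A_tv\|^4\bigr]\le\frac{Cb^4}{n^2}.
$$
For the other terms in (\ref{eq:chain}), let $\Theta=\E[uv^*\mid y]=\E[\widehat u_mv^*\mid y]$. The inequalities of Jensen and Bessel give
$$
\sum_t\E\bigl(\E[\zeta_t\mid y_1,\dots,y_{t-1}]\bigr)^2\le\frac{\lambda^2}{n}\,\E\sum_t\ip{A_t}{\Theta}^2\le\frac{\lambda^2}{n}\,\E\|\Theta\|_F^2.
$$
Let $(u',v')$ be a conditionally independent copy of $(u,v)$ given $y$, with corresponding means $\widehat u_m',\widehat v_m'$. Given $u,u',y$, the vectors $v,v'$ are independent and have covariance at most $I$, so
$$
\E\ip{v}{v'}^2\le n+\E\bigl[\|\widehat v_m\|^2+\|\widehat v_m'\|^2+\|\widehat v_m\|^2\|\widehat v_m'\|^2\bigr]\le Cn.
$$
By Cauchy--Schwarz, $\E\|\Theta\|_F^2=\E[\ip{\widehat u_m}{\widehat u_m'}\ip{v}{v'}]\le Cb\sqrt n$.

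Since $m\le n^{1.1}$, the sum (\ref{eq:chain}) is at most $C(b/\sqrt n+mb^4/n^2)\le Cn^{-0.4}$. For large $C_0$ this contradicts Pinsker's inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
By (\ref{eq:range}), the three norm bounds in (\ref{eq:good}) hold with probability at least $0.999$. To bound $\sigma_r(M)$, let $\mu=1+5\delta$ and $z=\mu+1/\mu\ge2+4\eps$, and define
$$
Y=\frac1{\sqrt n}\begin{pmatrix}0&G\\G^*&0\end{pmatrix},\qquad
\Phi=\frac1{\sqrt n}\begin{pmatrix}U&0\\0&V\end{pmatrix},\qquad
J=\begin{pmatrix}0&I_r\\I_r&0\end{pmatrix}.
$$
The eigenvalues of $Y+\lambda\Phi J\Phi^*$ are $\pm\sigma_i(M)$. When $\|Y\|\le2+\eps/2$, the matrix $R=(zI-Y)^{-1}$ is positive definite with $\|R\|\le1/\eps$. Put $K=\Phi^*R\Phi$.

It suffices to show that $K\succ I/\lambda$. Indeed, for $\xi=(\theta,\theta)$ with $0\ne\theta\in\R^r$, the vector $w=R\Phi K^{-1}\xi$ then satisfies $\Phi^*w=\xi$ and
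$$
w^*(Y+\lambda\Phi J\Phi^*-zI)w=\lambda\|\xi\|^2-\xi^*K^{-1}\xi>0.
$$
These vectors, together with $0$, form a subspace of dimension $r$, so $\sigma_r(M)>z$.

The two diagonal blocks of $R$ have the same trace, so $\E[K\mid G]$ is a multiple of the identity. For a fixed unit $\xi\in\R^{2r}$, the vector $\Phi\xi$ has independent centered Gaussian entries of variance at most $1/n$. The Hanson--Wright inequality and a $1/4$-net give, with probability at least $0.999$,
\begin{equation}\label{eq:K}
\|K-\E[K\mid G]\|\le C\eps^{-1}\sqrt{r/n}.
\end{equation}
We thus need to bound only one diagonal entry of $K$. Let $v$ be the first column of $V$ and $f_1=(0,v/\|v\|)$, so that $K_{r+1,r+1}=(\|v\|^2/n)f_1^*Rf_1$.

We use the bidiagonal form of a Gaussian matrix~\cite{S}. It extends $f_1$ to an orthonormal basis $f_1,f_2,\dots$ in which $\sqrt n\,Y$ is tridiagonal, with zero diagonal and with off-diagonal entries distributed as $\chi_n,\chi_{n-1},\chi_{n-1},\chi_{n-2},\dots$. Let $h=\lceil C\delta^{-1}\log(2/\delta)\rceil$ and $\eta=n^{-1/4}$. With probability at least $0.999$, both $\|v\|^2/n$ and the first $h$ off-diagonal entries of $Y$ are at least $1-\eta$. Take $w=\sum_{j=1}^h\mu^{-j}f_j$, for which $\|w\|^2\le1/(\mu^2-1)$. Then
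\begin{align*}
f_1^*Rf_1&\ge2\ip{f_1}{w}-w^*(zI-Y)w\\
&\ge\frac2\mu-\Bigl(\mu+\frac1\mu\Bigr)\|w\|^2+\frac{2(1-\eta)}{\mu}\bigl(\|w\|^2-\mu^{-2h}\bigr)
\ \ge\ \frac1\mu-2\mu^{-2h}-\frac\eta\delta.
\end{align*}
Together with (\ref{eq:K}), this shows that the least eigenvalue of $K$ is at least
$$
\frac1\mu-2\mu^{-2h}-\frac{2\eta}{\delta}-C\eps^{-1}\sqrt{r/n}.
$$
If the constant in $h$ and then $C_0$ are large, the three error terms sum to less than $\delta/42\le1/\mu-1/\lambda$. This proves (\ref{eq:good}).

We turn to the procedure. Let $Z$ be an $r$-dimensional subspace containing the row space of $\widehat M$. With $T_h$ the Chebyshev polynomial of degree $h$, let $P$ be the orthogonal projection onto
$$
Z'=T_h\left(\frac{M^*M}{(2+\eps/2)^2}\right)Z.
$$
Computing $Z'$ takes $q=2h$ rounds of $r$ matrix-vector products.

Suppose that (\ref{eq:goal}) and (\ref{eq:good}) hold. Then $\|M\|\le31$, and $\sigma_{r+1}(M)\le2+\eps/2$ by Weyl's inequality. Writing $P_Z$ for the projection onto $Z$, we have $\|M(I-P_Z)\|\le\|M-\widehat M\|\le2+3\eps$. Let $Z_0$ be the span of the top $r$ right singular vectors of $M$. Every unit $w\in Z_0$ satisfies
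$$
2+4\eps\le\|Mw\|\le2+3\eps+31\|P_Zw\|,
$$
so $\|P_Zw\|\ge\eps/31$. Since $Z$ and $Z_0$ have the same dimension, every unit vector of $Z$ likewise has a component of norm at least $\eps/31$ in $Z_0$.

The polynomial defining $Z'$ has norm at most $1$ on $Z_0^\perp$, and its eigenvalues on $Z_0$ are at least $T_h(1+\eps)\ge(1+\delta)^h/2$. Thus $Z'$ has dimension $r$. If the constant in $h$ is large, every unit $w\in Z'$ has a component of norm at most $\eps/10$ in $Z_0^\perp$. For such $w$,
$$
2+3\eps\le\|Mw\|\le2+\frac\eps2+\frac{14}{\sqrt n}\|V^*w\|,
$$
and so $\|V^*w\|\ge\eps\sqrt n/6$. If the columns of $O$ are an orthonormal basis of $Z'$, all singular values of the $r\times r$ matrix $V^*O$ are therefore at least $\eps\sqrt n/6$. As $P=OO^*$, this is (\ref{eq:overlap}).
\end{proof}

\end{document}
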